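\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,microtype}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=30mm]{geometry}
\setlist{topsep=0.4ex,itemsep=0ex,parsep=0.4ex}
\newcommand{\defn}[1]{\emph{#1}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\lc}{\bar\kappa}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\had}{had}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{openproblem}[thm]{Open Problem}
\theoremstyle{definition}
\newtheorem*{claim}{Claim}

\title{\bf Treewidth, Maximum Degree, and Induced Minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Korhonen proved that graphs excluding a fixed planar graph as an induced minor have treewidth bounded by a function of their maximum degree. We prove that this function is linear. This is best possible, and answers the strongest form of a question of Bonnet, Hodor, Korhonen and Masa\v{r}\'ik. More strongly, every such graph $G$ has two vertices joined by $\Omega(\tw(G))$ internally disjoint paths.

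The main tool is a routing theorem that holds in all graphs. It also gives an induced Menger theorem with optimal dependence on the degree: if a graph with maximum degree $\Delta$ has $f(k)\Delta$ disjoint $(A,B)$-paths, then it has $k$ disjoint $(A,B)$-paths with no edges between them.
\end{abstract}

\section{Introduction}

By the Grid Minor Theorem~\cite{RS86}, excluding a planar minor bounds the treewidth. Excluding a planar \emph{induced} minor does not, as complete graphs show. So one asks what else large treewidth forces in such graphs, and at what rate. Campbell et al.~\cite{CDD} studied this question for the Hadwiger number. They call a hereditary class \defn{$(\tw,\had)$-bounded} if treewidth is bounded in it by a function of the Hadwiger number, and they showed that these are exactly the hereditary classes that exclude a planar induced minor. Among the main structural problems for these classes they list a conjecture of Gartland and Lokshtanov~\cite{Gartland}: every graph in such a class has a balanced separator dominated by boundedly many vertices.

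This conjecture predicts that treewidth is at most linear in the maximum degree $\Delta$. Korhonen~\cite{Korhonen} proved that it is bounded in terms of $\Delta$, confirming a conjecture of Aboulker, Adler, Kim, Sintiari and Trotignon~\cite{AAKST}. His bound is exponential in $\Delta^5$. Bonnet, Hodor, Korhonen and Masa\v{r}\'ik~\cite{BHKM} obtained a polynomial bound when a biclique is also excluded as a subgraph, and asked for a sequence of stronger bounds, ending with a linear one. Hickingbotham, Illingworth, Micek and Walczak~\cite{HIMW} recently proved the first of these, namely $\Delta^{c_H}$, where $H$ is the excluded graph. We prove the last.

\begin{thm}\label{thm:degree}
For every planar graph $H$ there is a constant $c_H$ such that every graph $G$ that excludes $H$ as an induced minor satisfies
\[\tw(G)\leq c_H\,\Delta(G).\]
\end{thm}

Complete graphs show that the dependence on $\Delta$ is optimal. In particular, these graphs have logarithmic treewidth whenever they have logarithmic maximum degree, which answers a question of Chudnovsky (see~\cite{BHKM}).

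Our proof does not really use degrees. Let $\lc(G)$ be the maximum number of internally disjoint paths between two distinct vertices of $G$. Since $\lc(G)\leq\Delta(G)$, Theorem~\ref{thm:degree} follows from our main result.

\begin{thm}\label{thm:main}
For every planar graph $H$ there is a constant $c_H$ such that every graph $G$ that excludes $H$ as an induced minor satisfies
\[\tw(G)\leq c_H\,\lc(G).\]
\end{thm}

This adds two linear characterisations to those in~\cite{CDD}.

\begin{cor}\label{cor:equiv}
For a hereditary class $\GG$, the following are equivalent.
\begin{enumerate}[(1)]
\item $\GG$ is $(\tw,\had)$-bounded;
\item $\GG$ excludes a planar graph as an induced minor;
\item $\tw(G)\in O(\lc(G))$ for $G\in\GG$;
\item $\tw(G)\in O(\Delta(G))$ for $G\in\GG$.
\end{enumerate}
\end{cor}

Here (1) and (2) are equivalent by~\cite{CDD}. If (2) fails, then $\GG$ contains subdivisions of arbitrarily large walls or their line graphs~\cite{AAKST}, so (4) fails.

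A basic difficulty with induced minors is the lack of an analogue of Menger's Theorem. Gartland, Korhonen and Lokshtanov~\cite{GKL} and Hendrey, Norin, Steiner and Turcotte~\cite{HNST} proved one that loses a factor exponential in a power of $\Delta$. Our method gives the correct dependence on $\Delta$, in all graphs.

\begin{thm}\label{thm:menger}
There is a function $f$ such that for every graph $G$ with maximum degree $\Delta\geq1$, all $A,B\subseteq V(G)$ and every $k\geq1$, either $G$ has $k$ pairwise disjoint and non-adjacent $(A,B)$-paths, or some set of at most $f(k)\Delta$ vertices meets every $(A,B)$-path.
\end{thm}

We do not prove the Gartland--Lokshtanov conjecture itself, and our constants $c_H$ and $f(k)$ are enormous.

The central problem in the proofs is the following. Suppose we have many disjoint paths, and each vertex is adjacent to only a tiny fraction of them. We want $n$ of them to induce a graph of bounded degree. No selection need work, because the paths may be so long that any $n$ of them have a common neighbour somewhere. Theorem~\ref{thm:routing} says that $n$ random paths can nevertheless be \emph{rerouted} so that both degree and congestion are bounded by constants independent of $n$. Wherever the paths interact repeatedly, the interactions let us change to fresh random paths. Meanwhile a few helper paths are kept apart from the rest, which permits induction on $n$. A density argument shows that it is enough to make this work for a small positive fraction of the random choices.

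Several ingredients come from earlier work. Ordering a minimal linkage goes back to Robertson, Seymour and Thomas~\cite{RST}. Cutting it into stretches with the same connectivity is inspired by Simon's factorisation forests~\cite{Simon}. Minimal connected sets are used to bound degrees as in~\cite{Korhonen,BHKM}. Our ladders are a variant of the path-of-sets systems of Chekuri and Chuzhoy~\cite{CC}. Finding induced minors by sampling from a flow follows Korhonen and Lokshtanov~\cite{KL}; see~\cite{DRSW} for a related flow--cut bound.

Section~\ref{sec:prelims} collects definitions and known results. Section~\ref{sec:routing} proves the routing theorem and Theorem~\ref{thm:menger}. Section~\ref{sec:random} constructs a well-spread random path in any graph excluding an induced minor. Section~\ref{sec:ladders} combines these to prove Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelims}

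Graphs are finite and simple. An \defn{induced minor} of $G$ is a graph obtained from $G$ by vertex deletions and edge contractions. For $X\subseteq V(G)$, let $N[X]$ consist of $X$ and all its neighbours, and let $N(X):=N[X]\setminus X$. Two vertices, sets or paths \defn{touch} if they intersect or are joined by an edge; otherwise they are \defn{anticomplete}. A set of vertices is \defn{connected} if it induces a connected subgraph. When we concatenate paths, we remove closed subwalks so as to obtain a path.

\subsection{Known results}

\begin{thm}[\cite{Korhonen}]\label{thm:korhonen}
For every planar graph $H$ and integer $\Delta$ there is an integer $g(H,\Delta)$ such that every graph with maximum degree at most $\Delta$ and treewidth at least $g(H,\Delta)$ contains $H$ as an induced minor.
\end{thm}

\begin{thm}[\cite{GKL,HNST}]\label{thm:bdmenger}
For all $k$ and $\Delta$ there is an integer $h(k,\Delta)$ such that every graph with maximum degree at most $\Delta$ and $h(k,\Delta)$ disjoint $(A,B)$-paths has $k$ pairwise anticomplete $(A,B)$-paths.
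\end{thm}

\begin{lem}[see \cite{Reed}]\label{lem:linked}
Every graph $G$ has a set $T$ of vertices such that for every set $S$ of fewer than $\tw(G)/3$ vertices, some component of $G-S$ contains more than half of $T$.
\end{lem}

An \defn{$r$-fat model} of $H$ in $G$ consists of connected sets $B_x$ for $x\in V(H)\cup E(H)$, such that $B_v$ meets $B_e$ whenever $v$ is an end of $e$, and every other pair is at distance at least $r$. A $2$-fat model yields $H$ as an induced minor: for each edge $uv$, add to $B_u$ the interior of a minimal path from $B_u$ to $B_v$ in $B_{uv}$. Hickingbotham et al.~\cite{HIMW} proved that excluding a fat minor bounds the asymptotic dimension. We need this at only one scale.

\begin{thm}[\cite{HIMW}]\label{thm:asdim}
For every graph $H$ there are integers $d$ and $D$ such that every graph with no $4$-fat model of $H$ has a vertex colouring with $d$ colours in which any two vertices of a monochromatic connected set are at distance at most $D$ in the graph.
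\end{thm}

We use the Local Lemma~\cite{AS} in the following form. If each of finitely many events has probability at most $p$ and is mutually independent of all but at most $D\geq1$ others, and $4pD\leq1$, then with positive probability none of them occurs. The next fact is immediate from inclusion--exclusion.

\begin{lem}\label{lem:overlap}
Among any $r\geq2$ events of probability at least $2/r$, some two occur together with probability at least $2/r^2$.
\end{lem}

\subsection{Tidy partitions}

Let $R_1,\dots,R_n$ be paths in $G$, not necessarily disjoint. An ordered partition of $\bigcup_iV(R_i)$ into \defn{blocks} is \defn{tidy} if:
\begin{enumerate}[label=(T\arabic*)]
\item each block meets at most $2000$ of the paths;
\item each vertex has at most $2000$ neighbours in earlier blocks; and
\item for each vertex $v$, at most $2000$ of the paths contain a neighbour of $v$ in a later block.
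\end{enumerate}

\begin{lem}\label{lem:tidy}
If $R_1,\dots,R_n$ have a tidy partition, then there are paths $R'_1,\dots,R'_n$ with the same respective ends, using only vertices of $\bigcup_iV(R_i)$, such that $\bigcup_iV(R_i')$ induces a graph with maximum degree at most $10^4$, and each vertex is in at most $4000$ of these paths.
\end{lem}

\begin{proof}
We treat the blocks in order. Let $B$ be the current block, restricted to the vertices still in use. For each component $K$ of $G[B]$ in turn, take a minimal connected set $K'\subseteq K$ containing the first and last vertex in $K$ of every path that meets $K$. Reroute each such path between these two vertices inside $K'$. For $v\in K'$, every leaf of a breadth-first search tree of $G[K']$ rooted at $v$ is one of the prescribed vertices. So $G[K']$ has maximum degree at most $4000$ by (T1).

Next, consider each vertex $v$ of each $K'$ in turn. Whenever a path contains at least three neighbours of $v$ in later blocks, replace its part strictly between the first and last of them by $v$. By (T3), at most $4000$ later neighbours of $v$ remain in use.

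No path gains a vertex of an untreated block, so (T1) and (T3) still apply when they are needed. Moreover, a vertex that is unused after a block has been treated is never used again. Hence all degrees are finally at most $2000+4000+4000$. A path contains $v$ only if it originally met the block of $v$ or a later neighbour of $v$, which gives the second bound.
\end{proof}

\section{Routing in cables}\label{sec:routing}

A \defn{cable} in $G$ consists of disjoint paths, called \defn{wires}, an integer $t^*\geq 0$, and for each wire $w$ a list $w_0,\dots,w_{t^*}$ of its vertices in order, in which a vertex may be repeated several times in a row. We require that for each time $t$, no edge of $G$ joins a vertex strictly before $w_t$ on a wire $w$ to a vertex strictly after $w'_t$ on a wire $w'$. In particular, wires are induced paths. The graph $G$ may have vertices outside the cable.

\begin{lem}\label{lem:cable}
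If $G$ has $m$ disjoint $(A,B)$-paths, then $G$ has a cable whose wires are $m$ disjoint $(A,B)$-paths.
\end{lem}

\begin{proof}
Choose the paths with fewest vertices in total, and let $G'$ be the subgraph they induce. Let $A'$ and $B'$ be their sets of first and last vertices. Call an $m$-set that separates $A'$ from $B'$ in $G'$ a \defn{cut}. The cuts are exactly the sets with one vertex on each path such that no edge goes from strictly before the set to strictly after it. So they are closed under the pathwise minimum $\wedge$ and maximum $\vee$. By minimality and Menger's Theorem, every vertex of $G'$ is in a cut.

Take a maximal chain of cuts from $A'$ to $B'$. If a vertex $v$ were strictly between consecutive cuts $X$ and $Y$, and $Z$ were a cut containing $v$, then $(X\vee Z)\wedge Y$ would extend the chain. So the chain defines a cable.
\end{proof}

A \defn{window} is an interval $[x,y]$ of times. For a wire $w$, let $w[x,y]$ be its subpath from $w_x$ to $w_y$. The set $w(x,y)$ of internal vertices of this subpath is the \defn{interior} of $w$ in the window; it may be empty. Let $I[x,y]:=\bigcup_wV(w[x,y])$ and $I(x,y):=\bigcup_ww(x,y)$. We often use the following fact.
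\begin{equation}\label{eq:local}
\text{Every vertex of the cable that touches $I(x,y)$ lies in $I[x,y]$.}
\end{equation}
In particular, $I(x,y)$ and $I(x',y')$ are anticomplete if $y\leq x'$.

A \defn{problem} consists of a graph $G$, a cable, a window $[x,y]$, a \defn{region} $\Omega\subseteq I(x,y)$, and a set of \defn{tokens} of the following two kinds.
\begin{itemize}
\item A \defn{fixed} token $i$ has an arbitrary path $P_i$ of $G$. There are at most $150$ fixed tokens.
\item A \defn{free} token $i$ has a non-empty set $Q_i$ of wires $w$ with $w(x,y)\subseteq\Omega$. It chooses its \defn{own wire} $w\in Q_i$ uniformly at random, independently of the other tokens, and $P_i:=w[x,y]$.
\end{itemize}
The \defn{density} of a subset of $Q_i$ is its size divided by $|Q_i|$. The problem is \defn{$M$-rich} if, for each vertex $v$ of $G$ and each free token $i$, the wires in $Q_i$ that touch $v$ have density at most $1/M$. Let $E$ be the set of ends of the paths of the free tokens. A \defn{solution} consists of a path $R_i$ with the same ends as $P_i$ for each token $i$, together with an ordered partition of their union, such that:
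\begin{enumerate}[label=(S\arabic*)]
\item $V(R_i)\subseteq\Omega\cup V(P_i)$ if $i$ is free, and $V(R_i)\subseteq\Omega\cup V(P_i)\cup E$ if $i$ is fixed;
\item the partition is tidy, and begins with the vertices of $E$ as singleton blocks;
\item for distinct free tokens $i$ and $j$, no end of $R_i$ touches $R_j$; and
\item every vertex outside $\Omega$ has at most $1000$ neighbours in earlier blocks.
\end{enumerate}
In this section, $o(1)$ denotes a quantity that tends to $0$ as $M\to\infty$, uniformly over all problems, with the number of tokens and the other numerical parameters held constant.

\begin{thm}\label{thm:routing}
For every $n$, an $M$-rich problem with $n$ tokens has a solution with probability $1-o(1)$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:menger} assuming Theorem~\ref{thm:routing}]
Let $n:=4000\,h(k,10^4)$. Choose $M$ so that $M$-rich problems with $n$ tokens have a solution with positive probability, and let $f(k):=2M$. If the second outcome fails, then Lemma~\ref{lem:cable} gives a cable of at least $M(\Delta+1)$ wires from $A$ to $B$. Take the window $[0,t^*]$, the region $I(0,t^*)$, and $n$ free tokens that choose among all wires. This problem is $M$-rich. By Lemma~\ref{lem:tidy}, some induced subgraph with maximum degree at most $10^4$ contains $n$ paths from $A$ to $B$, at most $4000$ through any vertex. By Menger's Theorem it has $h(k,10^4)$ disjoint $(A,B)$-paths. Now apply Theorem~\ref{thm:bdmenger}.
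\end{proof}

We prove Theorem~\ref{thm:routing} by induction on $n$. If $n\leq200$, take $R_i:=P_i$ and put all vertices outside $E$ in one block. Only (S3) can fail, and it does so with probability $o(1)$. \emph{For the rest of this section, $n>200$ and the theorem holds for fewer than $n$ tokens.}

\subsection{Conditioning, shortcutting and gluing}

Suppose each $Q_i$ is partitioned into boundedly many classes. With probability $1-o(1)$, every wire is chosen from a class of density at least $M^{-1/2}$, and conditioned on such classes the problem is $\sqrt M$-rich. So we may condition freely on boundedly many properties of individual wires. For example, we may apply a statement about problems on the event that the interiors of some independent random wires lie in a given region.

\begin{lem}\label{lem:shortcut}
Let $v_1,\dots,v_r$ be a sequence of vertices, and let a family of connected sets, called \defn{hubs}, be given. There is a rule for keeping a subsequence, including $v_1$ and $v_r$, such that:
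\begin{enumerate}[(a)]
\item consecutive kept terms were consecutive originally or touch a common hub;
\item each hub touches at most two kept terms; and
\item if the sequence is fixed, and the wires of boundedly many free tokens each determine boundedly many hubs contained in that wire, then with probability $1-o(1)$ each kept term touches hubs of at most two wires.
\end{enumerate}
\end{lem}

\begin{proof}
From a kept term $v_i$, jump to the last later term that touches a common hub with $v_i$. If there is none, go to $v_{i+1}$. Then (a) and (b) hold.

Let $v_j$ be a kept term that touches a hub $X$, and let $v_i$ be the previous kept term that touches any hub. If there is no such $v_i$, then $v_j$ is the first term to touch $X$. If we jumped from $v_i$, then $v_j$ is the last term to touch some hub. Otherwise $v_i$ is the last term to touch some hub, and $v_j$ is the first term after it to touch $X$. So $v_j$ is one of boundedly many terms, each determined by at most two wires. A third wire touches such a term with probability $o(1)$. This proves (c).
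\end{proof}

We call this operation \defn{shortcutting}. Applied to a path, it gives a path with the same ends that consists of kept vertices and vertices of hubs.

\begin{lem}\label{lem:glue}
Let $O$ be a set of vertices with an ordered partition, and let $\mathcal K$ be a family of pairwise anticomplete sets. For each $K\in\mathcal K$, consider a solution of a problem with region $\Omega_K\subseteq K$ and end set $E_K\subseteq O$, and select some of its paths, all lying in $K\cup O$. Suppose that $\Omega_K$ does not touch $O\setminus E_K$, and that each vertex of these paths outside $O$ has at most $1000$ neighbours in $O\setminus E_K$.

Form new paths from vertices of $O$ and selected paths, using each selected path at most once. List the blocks of $O$ first, and then the blocks of the solutions with $O$ removed, omitting unused vertices. Then \textup{(T1)--(T3)} hold for all blocks and vertices outside $O$.
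\end{lem}

\begin{proof}
Conditions (T1) and (T3) are inherited. The only new earlier neighbours of a vertex in $K\setminus O$ lie in $O\setminus E_K$. A vertex of $\Omega_K$ has none. Any other vertex has at most $1000$, and it had at most $1000$ earlier neighbours before, by (S4).
\end{proof}

\subsection{When the tokens are separated}

For a window $[x',y']$ inside $[x,y]$ and a set $Z$ of vertices, let
\[\Omega(x',y';Z):=(\Omega\cap I(x',y'))\setminus N[Z].\]
A \defn{division} consists of times $x=t_0\leq\dots\leq t_L=y$ with $L\leq17$, and sets $Z_1,\dots,Z_L$ of at most $1000$ vertices each. Its \defn{zones} are the components of the sets $\Omega(t_{j-1},t_j;Z_j)$. Zones are pairwise anticomplete. A token \defn{enters} a zone if at least three vertices of its path touch the zone. By \eqref{eq:local}, a subpath of a wire $w$ enters a zone of $[t_{j-1},t_j]$ only if $w(t_{j-1},t_j)$ touches that zone.

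\begin{lem}\label{lem:separated}
For an $M$-rich problem with at most $n$ tokens and any division, the probability that no zone is entered by $n$ tokens and yet there is no solution is $o(1)$.
\end{lem}

\begin{proof}
For a free token with wire $w$, call the vertices $w_{t_j}$ its \defn{pins}, and the non-empty sets $w(t_{j-1},t_j)$ its \defn{pieces}. With probability $1-o(1)$, no chosen wire touches any $Z_j$ or a pin of another token. Then a free token enters exactly the zones containing its pieces.

Fix $\delta>0$. A zone is \defn{big} if some free token has a piece in it with probability at least $\delta$. There are at most $17n/\delta$ big zones. A piece in any other zone is \defn{light}. With probability at least $1-17n^2\delta$, the light pieces lie in distinct zones. We condition on which big zones each free token enters, and show that the remaining failure probability is $o(1)$. This suffices, since $\delta$ is arbitrary.

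Shortcut the path of each fixed token, using as hubs the big zones that it enters. Consecutive kept vertices are adjacent or are joined by a \defn{crossing}, a path with interior in a big zone. Let $B_1$ be the set of all kept vertices. It is not random, and at most $300$ of its vertices touch any one big zone. Each fixed token has at most one crossing of each big zone. Now shortcut again, in two ways.
\begin{itemize}
\item Shortcut the sequence of kept vertices of each fixed token, with all pins and light pieces as hubs. Let $B$ consist of the vertices that are kept again and lie in no hub.
\item Shortcut each crossing of a big zone $K$, using as hubs the pins of the free tokens that do not enter $K$.
\end{itemize}
With probability $1-o(1)$, the conclusion of Lemma~\ref{lem:shortcut}(c) holds each time.

For each big zone $K$ we define a problem in its window. The region $\Omega_K$ consists of the vertices of $K$ that touch neither $B_1$ nor a pin of a free token not entering $K$. The fixed paths are the shortcut crossings of $K$. The free tokens are those that enter $K$. The region and the fixed paths do not depend on the wires of these free tokens, whose pieces lie in $\Omega_K$ with probability $1-o(1)$. If $K$ is entered by fewer than $n$ tokens, then by induction this problem has a solution with probability $1-o(1)$.

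Assume all these events occur. A free token follows its wire, with the solutions substituted in big zones. A fixed token follows its twice-shortcut sequence, with the solutions substituted for the crossings it still needs. Then (S1) holds. No pin touches the new path of another free token, by the choice of $\Omega_K$ and by (S3) for the smaller problems. This gives (S3).

Let $O$ consist of the following blocks, in order: the pins as singletons, starting with $E$; the set $B$; and the light pieces. We check (T1)--(T3) for them.
\begin{itemize}
\item A pin touches at most $151$ paths and at most $17$ other pins.
\item Only fixed tokens use $B$. A vertex of $B$ touches pins and light pieces of at most two free tokens, and touches no $\Omega_K$. So it has at most $36$ earlier neighbours, and its later neighbours lie on at most $152$ paths.
\item A light piece meets at most $151$ paths. It touches at most two pins, at most $300$ vertices of $B$, and no later block.
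\end{itemize}
A vertex outside $O$ in the solution for $K$ has neighbours in $O\setminus E_K$ only if it is a kept vertex of a crossing, and then it has at most $300+36$. So the partition is tidy by Lemma~\ref{lem:glue}. Every used vertex outside $\Omega$ is in $E\cup B$, which gives (S4).
\end{proof}

\subsection{When the wires mix}

Let $J$ be a set of at least two free tokens and let $0<\gamma<1/10$. A window $[x',y']$ inside $[x,y]$ is \defn{$(J,\gamma)$-mixing} if for every set $Z$ of at most $1000$ vertices, some component $C$ of $\Omega(x',y';Z)$ has the following property: for each $i\in J$, the wires $w\in Q_i$ that do not touch $Z$ and satisfy $\emptyset\neq w(x',y')\subseteq C$ have density at least $1-\gamma$. This component is unique. A window containing a mixing window is mixing.

A \defn{split} of $[x',y']$ consists of a set $Z$ of at most $1000$ vertices and two \defn{sides} $Y\subseteq Q_i$ and $Y'\subseteq Q_j$, where $i\neq j$, such that no wire in $Y\cup Y'$ touches $Z$, and no component of $\Omega(x',y';Z)$ meets wires from both sides. If a division uses $[x',y']$ with the set $Z$, then no zone of $[x',y']$ is entered by two tokens that follow wires from opposite sides. This remains true if $\Omega$ is replaced by a subset.

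\begin{lem}\label{lem:split}
If $M\geq8000/\gamma$, then every window that is not $(J,\gamma)$-mixing has a split with $i,j\in J$ whose sides have density at least $\gamma/4$.
\end{lem}

\begin{proof}
Take $Z$ witnessing that the window is not mixing, and discard the wires that touch $Z$. These have density at most $\gamma/8$. Classify the other wires by the component containing their interior, giving each wire with empty interior its own class. If every $i\in J$ has a class of density at least $1-\gamma/2$ in $Q_i$, then two of these classes differ, and they give the sides. Otherwise, for some $i\in J$ we can group the classes into two parts, each of density at least $\gamma/4$ in $Q_i$. For any other $j\in J$, one part has density at least $1/3$ in $Q_j$. Use that part for $j$ and the other for $i$.
\end{proof}

The next lemma contains the main construction.

\begin{lem}\label{lem:box}
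For every $\eta\in(0,1)$ there is $c>0$ such that the following holds for all sufficiently large $M$. In every $M$-rich problem with $n$ tokens, the sets $Q_i$ can be replaced by subsets of density at least $c$ so that there is a solution with probability at least $1-\eta$.
\end{lem}

\begin{proof}
Let $\gamma_2:=\eta/(100n^3)$, $\gamma_1:=\gamma_2/20$ and $c:=\gamma_1/4$.

\medskip\noindent\textbf{Step 1: Windows.}
Initially let $J$ be the set of free tokens, so $|J|\geq51$. Perform the following operation four times at the left end, and then four times at the right end, of what remains of $[x,y]$. Cut off the shortest $(J,\gamma_1)$-mixing window. It consists of a window that is not mixing and a window of length one, which has empty interior. Take a split of the former, with sides $Y\subseteq Q_i$ and $Y'\subseteq Q_j$. Replace $Q_i$ and $Q_j$ by $Y$ and $Y'$, call $i$ and $j$ \defn{marked}, and remove them from $J$.

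Suppose that before one of these operations, or after the last, what remains is not $(J,\gamma_1)$-mixing. Then mark two more tokens using a split of it. We obtain a division in which no zone is entered by all tokens, and Lemma~\ref{lem:separated} finishes the proof.

Otherwise there are $16$ marked tokens and $|J|\geq35$. From the remaining middle part, repeatedly cut off the shortest $(J,\gamma_2)$-mixing window at the left, and add the final remainder to the last of these windows. We obtain times $x=t_0<\dots<t_q=y$. We refer to $t_k$ as \defn{station $k$} and to $[t_{k-1},t_k]$ as \defn{window $k$}. Windows $5,\dots,q-4$ are the \defn{middle} windows. Every window has a division with at most two parts of non-empty interior, and we have a split for each of these parts. For a middle window, list the sides of these splits as $Y^1_k,\dots,Y^4_k$, with repetition if necessary. Each has density at least $\gamma_2/4$ in some $Q_i$ with $i\in J$.

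All windows are $(J,\gamma_2)$-mixing. Let $C_k(Z)$ be the corresponding component for window $k$, and let $C_k:=C_k(\emptyset)$.

\medskip\noindent\textbf{Step 2: Stems and protected windows.}
Let $\widehat C_k:=N[C_k]\cap\Omega$, and consider a fixed token $i$. If $P_i$ touches no $\widehat C_k$, call $P_i$ a \defn{stem}. Otherwise, follow $P_i$ from one end until it first touches some $\widehat C_k$, and if necessary add one vertex of $\widehat C_k$ so that the last vertex touches $C_k$. Call this path a \defn{stem attached to window $k$}, and call its last two vertices \defn{tips}. Do the same from the other end. There are at most $600$ tips, and no other vertex of a stem touches any $\widehat C_k$.

A window is \defn{crowded} if stems of at least $102$ tokens are attached to it. There are at most $300$ stems, so at most two windows are crowded. The crowded windows and windows $1$ and $q$ are \defn{protected}. Nothing so far is random.

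\medskip\noindent\textbf{Step 3: Legs.}
Now choose the own wires of the free tokens. Let $A\subseteq E$ be the set of ends of the marked tokens. A \defn{stop} of a wire is an unprotected window $k$ in which its interior is non-empty and contained in $C_k(A)$. A \defn{leg} will be a triple $(w,l,r)$, instructing a token to use the wire $w$ at stations $l,\dots,r-1$. It \defn{covers} the windows $k$ with $l<k<r$.

Fix $s\in\{1,2,3,4\}$. For each middle window $k$, delete from $Y^s_k$ the wires that touch $A$, those with no stop among the first four windows, and those with no stop among the last four. Both groups of four contain an unprotected $(J,\gamma_1)$-mixing window. So the remaining density is at least $\gamma_2/4-2\gamma_1-o(1)\geq\gamma_2/8$. Each remaining wire $w$ gives a \defn{candidate for $k$}: the leg $(w,l,r)$, where $l$ and $r$ are the nearest stops of $w$ with $l<k<r$.

For a crowded window $f$, say that $k$ is \defn{tied} to $f$ if at least half of the candidates for $k$ cover $f$. We select legs as follows.
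\begin{itemize}
\item For each crowded $f$, consider the first and the last window tied to $f$ (if any), and also $f$ itself if it is a middle window. For each of these, select independently and uniformly one of its candidates that covers $f$. These at most six \defn{random legs} cover all tied windows.
\item Every untied middle window has a candidate that covers no protected window. Select a minimal family of such candidates covering all untied middle windows. In left-to-right order they satisfy $r_j\leq l_{j+2}$, so two tokens can take them alternately.
\end{itemize}
Giving each random leg its own token, we need eight tokens for each $s$. Set aside $32$ tokens of $J$ for this purpose. These and the $16$ marked tokens are the \defn{helpers}. All other tokens, fixed or free, are \defn{ordinary}. At least three ordinary tokens are free.

Finally, a marked token with own wire $w$ receives the legs $(w,0,r)$ and $(w,l,q+1)$, where $r$ and $l$ are the first and last stops of $w$ among the middle windows. If there are no such stops, it receives $(w,0,q+1)$.

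\medskip\noindent\textbf{Step 4: The problem in each window.}
Every free token is present at all stations. A fixed token with stems attached to windows $k\leq k'$ is present at stations $k,\dots,k'-1$, and it \defn{switches} in windows $k$ and $k'$. Other fixed tokens are never present. A token present at both stations of a window either \defn{switches} or \defn{stays} in it, according to the following rules.
\begin{itemize}
\item Number the unprotected windows consecutively. An ordinary token $i\in\{1,\dots,n\}$ switches in those whose number is $i$ modulo $n$, and stays otherwise.
\item A helper stays in protected windows and in windows covered by its legs, and switches otherwise.
\end{itemize}
The switches divide the stations of a token into intervals, called \defn{rides}. Each leg is a ride and already has a wire. The other rides are \defn{short}; each has at most $n+4$ stations. A short ride containing station $0$ or $q$ uses the token's own wire. Every other short ride uses a \defn{fresh} wire, chosen independently and uniformly from $Q_{j_0}$ for one fixed $j_0\in J$.

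If a token uses $w$ at station $k$, then $w_{t_k}$ is its \defn{pin} there. The \defn{track} of a ride on stations $l,\dots,r-1$ is $w[t_l,t_{r-1}]$. If $w$ has non-empty interior in windows $l$ and $r$ (whenever these exist), then:
\begin{enumerate}[label=(R)]
\item every vertex of the track in $I[t_{k-1},t_k]$ is a pin of this ride at station $k-1$ or $k$, or else $l<k<r$ and the vertex is in the interior of $w$ in window $k$.
\end{enumerate}
Indeed, the track is strictly after station $l-1$ and strictly before station $r$. This applies to every leg.

Let $Z_k$ consist of the tips and the pins of helpers at stations $k-1$ and $k$. So $|Z_k|\leq696$. By (R), every vertex of $A$ that touches $I(t_{k-1},t_k)$ is in $Z_k$. Hence $C_k(Z_k)\subseteq C_k(A)\subseteq C_k$.

Call window $k$ \defn{good} if the four conditions (W1)--(W4) below hold. The first two concern the wire $w$ of each short ride containing station $k-1$ or $k$.
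\begin{enumerate}[label=(W\arabic*)]
\item The interior of $w$ in window $k$ is non-empty and contained in $C_k(A)$. If the token is ordinary, it is contained in $C_k(Z_k)$.
\item The wire $w$ touches no tip, and no pin of another token at station $k-1$ or $k$.
\end{enumerate}
Given these, we define a problem in window $k$. It has tokens of two kinds.
\begin{itemize}
\item A token that stays, on a wire $w$ with non-empty interior in $C_k$, contributes the \defn{passage} $w[t_{k-1},t_k]$. The passage is free if the token is ordinary or the window is protected. Otherwise it is fixed.
\item A token that switches contributes a fixed \defn{connector}. This is a path joining its two pins, where the last vertex of a stem takes the place of a missing pin. Its interior lies in $C_k$ if the token is fixed in the original problem, in $C_k(A)$ if it is a helper, and in $C_k(Z_k)$ if it is ordinary and free. It is chosen by a rule depending only on its ends and this set.
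\end{itemize}
Let $E_k$ be the set of ends of the free passages. The region $\Omega_k$ consists of the vertices of $C_k$ that touch no tip and no pin at station $k-1$ or $k$ of a token without a free passage.

In a protected window, only originally fixed tokens contribute fixed paths. In an unprotected window there are at most $101+48+1=150$ fixed paths. So the bound on fixed tokens is respected. The remaining conditions are as follows.
\begin{enumerate}[label=(W\arabic*),start=3]
\item The interiors of all free passages lie in $\Omega_k$, and the problem has a solution.
\item For each helper that stays and has non-empty interior outside $C_k$, shortcut this interior, using as hubs the pins of ordinary tokens at stations $k-1$ and $k$. Then each kept vertex touches at most four of these pins.
\end{enumerate}

\begin{claim}
If (W1) and (W2) hold, then no zone of the problem in window $k$, for the division from Step 1, is entered by $n$ tokens.
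\end{claim}

\begin{proof}
In each of the first and last four windows, two marked tokens stay on opposite sides of the split. Now let $k$ be a middle window. If a candidate for $k$ was selected for each $s$, then two helpers stay on opposite sides of each split. This is always the case if $k$ is protected.

Otherwise $k$ is unprotected and is covered by a selected candidate $(w,l,r)$ for some other window. Then $k$ is not a stop of $w$, and $w$ does not touch $A$. So the interior of $w$ is empty or lies in a component of $\Omega(t_{k-1},t_k;A)$ other than $C_k(A)$. On the other hand, some ordinary free token stays, and its interior lies in $C_k(A)$. Since $\Omega_k$ does not touch $Z_k$, it does not touch $A$. So no zone is entered by both tokens.
\end{proof}

\noindent\textbf{Step 5: Making all windows good.}
We show that each window $k$ fails to be good with probability at most $3n\gamma_2$. The wire of a short ride is independent of $A$ and of the pins of the other tokens. For an ordinary token it is also independent of $Z_k$. So (W1) fails with probability at most $2n\gamma_2$, while (W2) and (W4) fail with probability $o(1)$.

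For (W3), first let $k$ be unprotected. Condition on everything except the wires of the ordinary tokens that stay in window $k$. On the event (W1), these tokens are exactly those with free passages, and $\Omega_k$ and the fixed paths are determined by the conditioning. By the claim and Lemma~\ref{lem:separated}, the probability that (W1) and (W2) hold but (W3) fails is $o(1)$.

Now let $k$ be protected. The wires used at its stations are own wires, fresh wires and wires of random legs. Given all own wires, a random leg uses any particular wire $w$ with probability at most $(16/\gamma_2)\sum_{i\in J:\,w\in Q_i}1/|Q_i|$. So, at the cost of a bounded factor in probability, we may regard all these wires as independent, each uniform in some $Q_i$. There are boundedly many ways to specify which of them each token uses at the two stations, and which give passages. For each specification, condition on the wires that do not give passages. This determines $\Omega_k$ and the connectors. The claim and Lemma~\ref{lem:separated} again bound the failure probability by $o(1)$.

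Next, expose the own wires and the legs. Call a window \defn{exceptional} if it is protected or is among the first or last $n+5$ windows. There are at most $3n$ of these. In any other window all short rides use fresh wires, so the bound $3n\gamma_2\leq1/(10n)$ holds for every outcome of the exposure. By Markov's inequality, with probability at least $1-90n^3\gamma_2$, every exceptional window also has conditional failure probability at most $1/(10n)$. With probability $1-o(1)$ we also have:
\begin{enumerate}[label=(W0)]
\item No end of a free token touches the own wire of another free token. When each stem is shortcut with the vertices of $E$ as hubs, each kept vertex touches at most four vertices of $E$.
\end{enumerate}
So with probability at least $1-\eta$, the exposure satisfies all these conditions. Fix such an exposure. Whether a window is good now depends only on the fresh wires at its two stations. So this event is mutually independent of the corresponding events for all but $2n+8$ other windows. By the Local Lemma, we can choose the fresh wires so that all windows are good.

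\medskip\noindent\textbf{Step 6: Assembling a solution.}
For each token, concatenate its shortcut stems, its pins, its shortcut interiors from (W4), and its paths in the solutions from (W3). Call the result $R_i$. By (W1), statement (R) now holds for every ride, and all tracks other than those on own wires lie in $\Omega$.

Call a pin \defn{ordinary} if its token is ordinary, and \defn{inner} if its station is neither $0$ nor $q$. An ordinary inner pin at station $k$ lies in $\widehat C_k\cap I(t_{k-1},t_{k+1})$. Using \eqref{eq:local}, (R), (W2) and the fact that wires are induced, we obtain:
\begin{enumerate}[label=(P)]
\item An ordinary pin touches no pin of another token. An ordinary inner pin touches no vertex of $E$ and no stem.
\end{enumerate}

\emph{Condition} (S1). Suppose a token uses a vertex outside $\Omega$ and outside its original path. This vertex is a pin of another token, so it lies in $E$. A free token uses pins of other tokens only in unprotected windows, where they are ordinary inner pins, or as hubs in (W4). By (W0), no vertex of $E$ is used as such a hub. So (S1) holds.

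\emph{Condition} (S3). Let $v$ be an end of a free token $i$, say at station $0$, and let $j\neq i$ be free. The path $R_j$ consists of vertices of its tracks, ordinary inner pins, vertices of the regions $\Omega_k$, and interiors of connectors, which lie in $C_k(A)$ for unprotected $k$. By (P), ordinary inner pins do not touch $v$.

If $i$ is unmarked, then $i$ has a free passage in window $1$, so only vertices in $I[t_0,t_1]$ matter. There $j$ uses its own wire, and has a free passage or none. So (W0) and (S3) for window $1$ apply.

If $i$ is marked, then $v\in A$. The tracks of $j$ do not touch $v$, by (W0), the choice of candidates, and (W2) with (R). Neither do the interiors of its connectors. If $v$ touches $\Omega_k$, then $i$ has a free passage in window $k$ with end $v$. Then $k$ is protected, so $j$ has a free passage or none, and (S3) for window $k$ applies.

\emph{Conditions} (S2) \emph{and} (S4). The \defn{anchors} are the ordinary pins, together with the pins of helpers at stations of protected windows. There are at most $8\cdot48=384$ anchors of the second kind. All vertices of $E$ and of the sets $E_k$ are anchors. Let $B$ consist of the remaining pins, kept vertices of stems, and kept vertices from (W4). Let $O$ consist of the anchors as singleton blocks, starting with $E$, followed by the block $B$.

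By (R), every vertex of $O$ that touches $C_k$ is a tip or a pin at station $k-1$ or $k$. So $\Omega_k$ does not touch $O\setminus E_k$. At most $696+2\cdot151<1000$ vertices of $O\setminus E_k$ touch $C_k$. By Lemma~\ref{lem:glue}, it remains to consider $O$.

The paths of ordinary free tokens consist of ordinary pins and vertices of the sets $\Omega_k$ and $C_k(Z_k)$. So they contain no vertex of $B$ and no later neighbour of one. There are at most $198$ other tokens, which gives (T1) and (T3) for $B$. By (P), (W0) and (W4), a vertex of $B$ has at most $384+4$ earlier neighbours.

By (P), an anchor touches at most $384+2$ other anchors. Suppose an anchor at station $k$ touches the path of an ordinary free token other than its own. By (P), the definitions of the regions and connectors, and (S3) for the windows, the anchor is ordinary and that token switches in one of the windows $k-1,\dots,k+2$. Hence an anchor touches at most $198+5$ paths. So the partition is tidy. Every used vertex outside $\Omega$ lies in $O$, which gives (S4).
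\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:routing}]
Let $p(M)$ be the supremum of the probability of having no solution, over all $M$-rich problems with $n$ tokens. It is non-increasing in $M$. Suppose its limit $p^*$ is positive, and apply Lemma~\ref{lem:box} with $\eta:=p^*/2$. Given an $M$-rich problem with $M$ large, let $Q_i'$ be the resulting subsets.

Condition on whether each wire lies in $Q_i'$ or in $Q_i\setminus Q_i'$. With probability at least $c^n$, all wires lie in the sets $Q_i'$, and then the failure probability is at most $p^*/2$. With probability at most $2n/\sqrt M$, some wire lies in a class of density less than $M^{-1/2}$. In every other case the failure probability is at most $p(\sqrt M)$. Hence
\[p(M)\leq p(\sqrt M)-c^n\big(p(\sqrt M)-p^*/2\big)+2n/\sqrt M.\]
Letting $M\to\infty$ gives $p^*\leq p^*-c^np^*/2$, a contradiction.
\end{proof}

\section{Random paths}\label{sec:random}

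From now on, write $\tau:=\tw(G)+1$. This section shows that an induced-minor-free graph has a random path that uses each vertex with probability $O(1/\tau)$, yet is likely to touch an independent copy of itself.

\begin{lem}\label{lem:random}
For every graph $H$ without isolated vertices there are $K\geq1$ and $p>0$ with the following property. Every graph $G$ with at least one edge that excludes $H$ as an induced minor has a random, possibly empty, induced path $P$ such that $\Pr(v\in P)\leq K/\tau$ for each vertex $v$, and two independent copies of $P$ touch with probability at least $p$.
\end{lem}

\begin{proof}
Take $T$ from Lemma~\ref{lem:linked}, and $d$ and $D$ from Theorem~\ref{thm:asdim}. Let $K:=16(d+1)(D+1)$.

\begin{claim}
For all non-negative vertex weights $\omega$ with total $1$, there is a set $T'\subseteq T$ with $|T'|>|T|/2$ in which any two vertices are joined by a path of weight at most $K/\tau$.
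\end{claim}

\begin{proof}
Let $\rho:=8(d+1)/\tau$. Obtain $G_0$ by deleting the fewer than $1/\rho$ vertices of weight more than $\rho$. Let $G^+\supseteq G_0$ be the graph in which two vertices are adjacent if $G_0$ has a path of weight at most $2\rho$ between them. Replacing edges by such paths turns a $4$-fat model in $G^+$ into a $2$-fat model in $G_0$. So Theorem~\ref{thm:asdim} gives a colouring of $G^+$, with classes $V_1,\dots,V_d$.

Let $f_i(v)$ be the minimum weight of a path in $G_0$ from $V_i$ to $v$. Choose $\theta\in(0,\rho)$ uniformly, and delete each $v$ with $f_i(v)-\omega(v)<\theta\leq f_i(v)$ for some $i$. For some $\theta$, at most $d/\rho$ vertices are deleted. Altogether we have deleted at most $\tau/8<\tw(G)/3$ vertices. So some remaining component $C$ contains more than half of $T$.

Choose $i$ such that $C$ meets $V_i$. Then $f_i<\theta$ on $C\cap V_i$, and this inequality propagates along the edges of $C$. Map each $v\in C$ to a vertex of $V_i$ attaining $f_i(v)$. Adjacent vertices have images that are equal or adjacent in $G^+$. So the images form a monochromatic connected set in $G^+$. Hence any two vertices of $C$ are joined by a path of weight at most $(2D+2)\rho=K/\tau$.
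\end{proof}

Consider families that assign an induced path to each pair in $T'\times T'$, for some $T'\subseteq T$ with $|T'|>|T|/2$, and the empty path to all other pairs in $T\times T$. By the claim and the Minimax Theorem, there is a random such family $(P_{xy})$ for which, with $x,y\in T$ uniform and independent, $P:=P_{xy}$ satisfies $\Pr(v\in P)\leq K/\tau$ for all $v$. The function $\pi(x,y):=\Pr(P_{xy}\neq\emptyset)$ has average at least $1/4$.

Let $H'$ be obtained by subdividing each edge of $H$ three times, and let $(U,U')$ be its bipartition. Map its vertices independently and uniformly to $T$. For each edge, with ends in $U$ and $U'$ mapped to $x$ and $y$, take an independent copy of $P_{xy}$. By two applications of Jensen's inequality, the expected product of $\pi$ over all of $U\times U'$ is at least $4^{-|U||U'|}$. So with at least this probability, all the chosen paths are non-empty.

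In that event, the paths of some two disjoint edges of $H'$ touch. Otherwise we obtain a $2$-fat model of $H$, by taking for each vertex the union of the paths at it, and for each edge the union of its two middle paths. The paths of two disjoint edges are independent copies of $P$. So we may take $p:=4^{-|U||U'|}/|E(H')|^2$.
\end{proof}

Given such a random path, let $\mu(X)$ be the probability that $P$ meets $X$. A path that meets $j$ components of $G-S$ has at least $j-1$ vertices in $S$. Therefore, for every $S\subseteq V(G)$,
\begin{equation}\label{eq:components}
\sum_{C\text{ a component of }G-S}\mu(C)\leq1+K|S|/\tau.
\end{equation}

\section{Ladders}\label{sec:ladders}

A \defn{ladder} of \defn{length} $\ell$ and \defn{width} $m$ in $G$ is a sequence $X_0,U_1,X_1,\dots,U_\ell,X_\ell$ of disjoint sets of vertices such that, with $G_i:=G[X_{i-1}\cup U_i\cup X_i]$:
\begin{itemize}
\item each $X_i$ has size $m$, and each $U_i$ is connected;
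\item $G_i$ has $m$ disjoint $(X_{i-1},X_i)$-paths, each with non-empty interior; and
\item every edge of $G$ between two vertices of the ladder lies in some $G_i$.
\end{itemize}

\begin{lem}\label{lem:ladderminor}
For every planar graph $H$ there are integers $\ell$ and $M$ such that every graph $G$ with a ladder of length $\ell$ and width $m>2M^2(\lc(G)+2)$ contains $H$ as an induced minor.
\end{lem}

\begin{proof}
Let $n:=8000\,(g(H,2\cdot10^4)+1)$. By Theorem~\ref{thm:routing}, choose $M$ so that $M$-rich problems with $n+1$ tokens fail with probability less than $1/n^2$. Let $\ell:=4Mn^2$.

By Lemma~\ref{lem:cable}, each $G_i$ has a cable of $m$ wires from $X_{i-1}$ to $X_i$. Concatenating these gives $m$ disjoint \defn{long paths}. Call $i$ \defn{bad} if some vertex of $G_i$ touches more than $m/M$ wires of its cable. If there are $4M$ bad indices, then there are $2M$ distinct such vertices. By Lemma~\ref{lem:overlap}, two of them touch at least $m/(2M^2)$ common long paths. Then $\lc(G)\geq m/(2M^2)-2$, a contradiction. So there are $\binom n2$ consecutive indices that are not bad. Assign them bijectively to the pairs from $\{1,\dots,n\}$.

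Choose long paths $L_1,\dots,L_n$ independently and uniformly. Consider the index $i$ assigned to $\{a,b\}$, and condition on $L_a$ and $L_b$. We define a problem in $G_i$, on the whole cable and with its whole interior as region. There are three fixed paths: the wires in $L_a$ and $L_b$, and a path through $U_i$ joining their first vertices. The other $n-2$ chosen wires are those of free tokens. This problem is $M$-rich. So for some choice of long paths, all $\binom n2$ problems have solutions.

Apply Lemma~\ref{lem:tidy} to each solution, and let $G'$ be induced by all the resulting paths. By (S1), the paths in $G_i$ use exactly those vertices of $X_{i-1}\cup X_i$ that lie on $L_1,\dots,L_n$. Hence $G'$ has maximum degree at most $2\cdot10^4$. For each $a$, take the union of the rerouted parts of $L_a$ and the rerouted joining paths for all pairs $\{a,b\}$ with $b>a$. These $n$ connected sets pairwise intersect, and each vertex is in at most $8000$ of them. In any tree-decomposition of $G'$, some bag meets them all. So $\tw(G')\geq n/8000-1$, and Theorem~\ref{thm:korhonen} applies.
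\end{proof}

\begin{lem}\label{lem:dichotomy}
For all $K\geq1$, $\alpha>0$ and $\ell$ there is a constant $C$ with the following property. Let $P$ be a random path in a graph $G$ with $\Pr(v\in P)\leq K/\tau$ for each vertex $v$. Call a connected set $D$ \defn{large} if $\mu(D)>\alpha$. Then either some set of at most $C\tau$ vertices meets every large set, or $G$ has a ladder of length $\ell$ and width at least $\tau/C$.
\end{lem}

\begin{proof}
Take a rooted tree-decomposition of $G$ with bags of size at most $\tau$. For a node $t$, let $V_t$ be the set of vertices that occur only in bags at or below $t$. A \defn{chain} of length $r$ below $t$ consists of successively lower nodes $t_1,\dots,t_r$ at or below $t$, and large sets $D_j\subseteq V_{t_j}$, where $D_j$ is disjoint from $N[V_{t_{j+1}}]$ for $j<r$.

Let $F(0):=0$ and $F(r):=1+(2K/\alpha)F(r-1)$. We show by induction that if there is no chain of length $r+1$ below $t$, then at most $F(r)$ bags together meet all large subsets of $V_t$. We may assume that $r\geq1$ and that there is a chain of length $r$ below $t$. Let $t'$ be a lowest node at or below $t$ with such a chain below it. Every large subset of $V_t$ meets $N[V_{t'}]$, since otherwise the chain extends. So it meets the bag at $t'$, or lies in $V_{t''}$ for a child $t''$ of $t'$. By \eqref{eq:components}, at most $2K/\alpha$ of the sets $V_{t''}$ contain a large set. Applying induction to these gives the bound.

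It remains to obtain a ladder from a sufficiently long chain. Let
\[u:=2\ell+1,\qquad b:=\lceil(K(u+1)+1)/\alpha\rceil,\qquad \varepsilon:=(b+2)^{-2}.\]
The pairs $(V(G)\setminus V_{t_j},\,N[V_{t_j}])$ are nested separations of order at most $\tau$, and $D_j$ lies strictly between the $j$th and the $(j+1)$th. For $i<j$, let $\lambda(i,j)\leq\tau$ be the minimum order of a separation nested between the $i$th and the $j$th. By Menger's Theorem, this is also the maximum number of disjoint paths between their separators. By Ramsey's Theorem, if the chain is long enough in terms of $b$, there are indices $i_0<\dots<i_{2b+1}$ on whose pairs $\lambda$ varies by at most $\varepsilon\tau$.

For $0\leq j\leq b$, choose a separation $\sigma_j$ attaining $\lambda(i_{2j},i_{2j+1})$, with separator $S_j$. Take $\lambda(i_0,i_{2b+1})$ disjoint paths between the two outermost separators. Each meets every $S_j$. Call one of them \defn{clean} if it meets each $S_j$ exactly once. At most $\varepsilon\tau$ of the paths meet any one $S_j$ more than once. So at most $(b+2)\varepsilon\tau$ vertices of each $S_j$, and at most $\tau$ vertices of $\bigcup_jS_j$, lie on no clean path.

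For $1\leq j\leq b$, the part of $G$ strictly between $\sigma_{j-1}$ and $\sigma_j$ has a large component $W_j$, and $N(W_j)\subseteq S_{j-1}\cup S_j$. Let $Y:=\bigcup_jN(W_j)$. By \eqref{eq:components}, $|Y|\geq(b\alpha-1)\tau/K\geq(u+1)\tau$. So the clean paths contain at least $u\tau$ vertices of $Y$. There are at most $\tau$ clean paths, each with at most $b+1$ vertices in $Y$. Hence at least $\tau/(b+1)$ of them contain $u$ distinct vertices $y_0,\dots,y_{2\ell}$ of $Y$, listed in order.

For each such path and each $h$, record indices $j(h)$ and $e(h)\in\{j(h)-1,j(h)\}$ with $y_h\in N(W_{j(h)})\cap S_{e(h)}$. Since the path is clean, $e$ is strictly increasing. Some $m\geq\tau/(b+1)^{2u+1}$ paths have the same record. Let $X_i$ be the set of their vertices $y_{2i}$. The set $W_{j(2i-1)}$ lies strictly between $\sigma_{e(2i-2)}$ and $\sigma_{e(2i)}$. Let $U_i$ be the component containing it in that part of $G$. On each of the $m$ paths, the vertices strictly between $y_{2i-2}$ and $y_{2i}$ also lie in that part, and they include a neighbour of $W_{j(2i-1)}$. So they lie in $U_i$. The separations $\sigma_{e(2i)}$ now show that $X_0,U_1,\dots,X_\ell$ is a ladder.
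\end{proof}

We can now prove our main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every planar graph is an induced minor of a grid (see~\cite{CDD}), so we may assume that $H$ is a grid with at least one edge. Take $K$ and $p$ from Lemma~\ref{lem:random}, and $\ell$ and $M$ from Lemma~\ref{lem:ladderminor}. By the Grid Minor Theorem, there is $\alpha>0$ such that every graph with treewidth at least $p/(48\alpha)-1$ has a subgraph with all degrees $2$ or $3$ and treewidth at least $g(H,3)$. Take $C$ from Lemma~\ref{lem:dichotomy}. Choose integers $N\geq\max\{2,1/\alpha\}$ and then $r\geq 2$ such that
\[(1+KC)\,2^{-6\alpha N}/\alpha<p/8\qquad\text{and}\qquad 2N^2KC/r<p/8.\]

Let $G$ exclude $H$ as an induced minor and have at least one edge. Suppose for a contradiction that $\tau/\lc(G)$, and hence also $\tau$, is sufficiently large in terms of these constants. Let $P$ be the random path from Lemma~\ref{lem:random}. By Lemma~\ref{lem:ladderminor}, $G$ has no ladder of length $\ell$ and width at least $\tau/C$. So there is a set $S$ with $|S|\leq C\tau$ such that $\mu(D)\leq\alpha$ for each component $D$ of $G-S$.

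Call a vertex $v$ \defn{heavy} if $\mu(N[v])\geq2/r$. Suppose there are $r$ heavy vertices. By Lemma~\ref{lem:overlap}, there are two of them, $v$ and $v'$, such that $P$ touches both with probability at least $2/r^2$. Then every set separating $v$ from $v'$ in $G-vv'$ has at least $2\tau/(r^2K)-2>\lc(G)$ vertices, contrary to Menger's Theorem. So fewer than $r$ vertices are heavy.

Take $N$ independent copies of $P$, and consider the following events.
\begin{enumerate}[(i)]
\item \emph{No vertex of $S$ on one path touches another path.} The probability that some path contains a heavy vertex is at most $NrK/\tau<p/8$. Each path contains at most $KC$ vertices of $S$ in expectation. So (i) fails with probability at most $p/8+2N^2KC/r<p/4$.
\item \emph{Each component of $G-S$ meets fewer than $6\alpha N$ paths.} A component $D$ violates this with probability at most $(e\mu(D)/(6\alpha))^{6\alpha N}\leq2^{-6\alpha N}\mu(D)/\alpha$. By \eqref{eq:components}, (ii) fails with probability less than $p/8$.
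\item \emph{At least $\frac p2\binom N2$ pairs of paths touch.} This holds with probability at least $p/2$.
\end{enumerate}
So some choice satisfies all three. Let $U$ be the union of the chosen paths, and obtain $G'$ from $G[U]$ by contracting each component of $G[U]-S$. Then $G'$ is an induced minor of $G$.

The paths become connected sets in $G'$, with each vertex in fewer than $6\alpha N$ of them. By (i), touching paths become intersecting sets. The intersection graph of these sets has treewidth less than $6\alpha N(\tw(G')+1)$, so it has fewer than $6\alpha N^2(\tw(G')+1)$ edges. By (iii), $\tw(G')+1\geq p/(48\alpha)$.

Hence $G'$ has a subgraph with all degrees $2$ or $3$ and treewidth at least $g(H,3)$. Every edge of $G'$ has an end in $S$. That end has degree at most $2$, by (i) and because the paths are induced. So the subgraph is induced. By Theorem~\ref{thm:korhonen} it contains $H$ as an induced minor, a contradiction.
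\end{proof}

We finish with a quantitative question. The density argument in Section~\ref{sec:routing} is applied once for each number of tokens, which is the main reason our constants are so large.

\begin{openproblem}
Can $c_H$ in Theorem~\ref{thm:main} be polynomial in $|V(H)|$? Can $f$ in Theorem~\ref{thm:menger} be linear?
\end{openproblem}

\end{document}
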